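\documentclass[10pt]{amsart}
\usepackage[margin=0.8in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ba}{\mathbf{a}}

\begin{document}
\title{Classification of minimal mass blow-up solutions for the cubic NLS on compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all solutions of the focusing cubic Schr\"odinger equation on a closed Riemannian surface that have the mass of the ground state and blow up in finite time. The metric and the external potential are arbitrary smooth ones. We first construct a seven-parameter family of such solutions from approximate solutions of infinite order. We then prove that there are no others, with no assumption on the blow-up rate. On a surface with Dirichlet boundary, the same holds for solutions that do not concentrate at the boundary. The proof combines modulation, a Virial estimate, and an almost conserved $L^2$ norm for the radiation, which replaces dispersion.
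\end{abstract}

\section{Introduction}
Let $(\Sigma,g)$ be a smooth compact Riemannian surface and let $V\in C^\infty(\Sigma;\R)$. We study the focusing cubic Schr\"odinger equation
\begin{equation}\label{nls}
\begin{cases}
i\partial_tu+\Delta u-Vu+|u|^2u=0,\qquad (t,x)\in\R\times\Sigma,\\
u|_{t=0}=u_0\in H^1_0(\Sigma),
\end{cases}
\end{equation}
with the Dirichlet condition if $\partial\Sigma\neq\emptyset$. Flat tori, the sphere and smooth bounded plane domains are included. Equations of this type describe the self-focusing of light and the collapse of condensates in a confined medium.

The flow conserves the mass $\|u\|_2^2$ and the energy
\[
E(u)=\int_\Sigma \frac12|\nabla u|^2+\frac12V|u|^2-\frac14|u|^4 .
\]
The threshold for blow-up is given by the ground state $Q$, the positive radial solution of $\Delta Q-Q+Q^3=0$ in $H^1(\R^2)$, which is unique by \cite{Kwong}. Solutions with $\|u_0\|_2<\|Q\|_2$ are global. In the plane, blow-up at the threshold is completely understood.

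\begin{theorem}[\cite{Merle}]\label{T0}
Let $u$ be an $H^1$ solution of $i\partial_tu+\Delta u+|u|^2u=0$ on $\R^2$ with $\|u\|_2=\|Q\|_2$ that blows up at a finite time $T>0$. Then there are $x_0,v\in\R^2$, $\omega>0$ and $\theta\in\R$ such that, with $\tau=T-t$,
\[
u(t,x)=\frac1{\omega\tau}Q\Big(\frac{x-x_0+\tau v}{\omega\tau}\Big)e^{i\theta+\frac{i}{\omega^2\tau}-\frac{i|x-x_0|^2}{4\tau}} .
\]
\end{theorem}

Merle's proof uses the pseudo-conformal symmetry, which \eqref{nls} does not have. Burq--G\'erard--Tzvetkov \cite{BGT03} constructed minimal mass blow-up solutions in plane domains. Antonini \cite{Antonini} and Banica \cite{Banica} bounded the blow-up rate of all such solutions from below, on the torus and in plane domains respectively. Banica--Carles--Duyckaerts \cite{BCD} constructed them for variable coefficients that are sufficiently flat at the blow-up point. The first classification without the symmetry is due to Rapha\"el--Szeftel \cite{RS}, for an inhomogeneous nonlinearity on $\R^2$. Boulenger \cite{Boulenger} adapted their method to some noncompact surfaces. More recent uniqueness theorems, such as \cite{CSZ,DP}, are also set in Euclidean space. To our knowledge, the analogue of Theorem \ref{T0} has remained open on every compact surface, including the flat torus. For a general metric, so has the existence of minimal mass blow-up solutions.

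The purpose of this paper is to settle both questions. Consider parameters $\sigma=(T,x_0,v,\omega,\theta)$, where $T\in\R$, $x_0\in\Sigma\setminus\partial\Sigma$, $v\in T_{x_0}\Sigma$, $\omega>0$ and $\theta\in\R/2\pi\mathbb Z$. For small $\tau=T-t>0$, set
\[
S_\sigma(t,x)=\frac1{\omega\tau}Q\Big(\frac{\operatorname{dist}(x,\exp_{x_0}(-\tau v))}{\omega\tau}\Big)e^{i\theta+\frac i{\omega^2\tau}} .
\]
Our first theorem provides the special threshold solutions.

\begin{theorem}\label{T1}
For every $\sigma$ there is a solution $U_\sigma$ of the equation in \eqref{nls}, defined on some interval $[T_0,T)$, such that
\[
\|U_\sigma\|_2=\|Q\|_2,\qquad \|U_\sigma(t)-S_\sigma(t)\|_2\lesssim T-t,\qquad \lim_{t\to T}(T-t)\|\nabla U_\sigma(t)\|_2=\omega^{-1}\|\nabla Q\|_2 .
\]
\end{theorem}

Our main theorem states that this list is complete.

\begin{theorem}\label{T2}
Let $u$ be a solution of \eqref{nls} with $\|u_0\|_2=\|Q\|_2$ that blows up at a finite time $T>0$.\\
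(a) If $\partial\Sigma=\emptyset$, then $u=U_\sigma$ for exactly one $\sigma$.\\
(b) If $\partial\Sigma\ne\emptyset$, the same conclusion holds provided $\limsup_{t\to T}\int_{\Sigma_0}|u(t)|^2>0$ for some compact $\Sigma_0\subset\Sigma\setminus\partial\Sigma$.
\end{theorem}

\begin{remark}
On a closed surface, every threshold solution outside a seven-parameter family therefore exists for all positive times. We assume nothing about the geodesic flow, and $x_0$ need not be a critical point of $V$ or of the curvature. We use no numerically verified spectral property.
\end{remark}

\begin{remark}
We do not decide whether a minimal mass solution can concentrate at the boundary, a question studied in \cite{Banica}. Nor do we describe the long-time behavior of global threshold solutions.
\end{remark}

We take our strategy from the classification of threshold solutions for the energy-critical inhomogeneous NLS by Liu--Yang--Zhang \cite{LYZ}, which builds on Duyckaerts--Merle \cite{DM}. There, a Virial estimate combined with modulation makes the distance to the ground state integrable in time. Integrability is upgraded to rapid decay. A positive quadratic form then identifies each rapidly converging solution with a special solution built from approximate ones.

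The upgrade is the step that fails on a compact surface. A minimal mass solution is a bubble of width $\lambda(t)$ plus radiation of mass $O(\lambda^2)$. That radiation can carry energy of order one at frequencies far above $\lambda^{-1}$. In \cite{RS} this is excluded by a dispersive estimate. On $\Sigma$ the radiation never leaves, and it may cross the bubble an unbounded number of times.

We show instead that the bubble cannot absorb it. The linearized flow around $Q$ conserves a positive form at the level of $L^2$, known in physics as the number of Bogoliubov quasi-particles \cite{Bog}. This form differs from the mass by a localized operator. It therefore makes sense on $\Sigma$ and does not see the geometry far from the bubble. In the nonlinear equation it changes at a cubic rate, which is exactly borderline. After changing its weights on finitely many eigenmodes, we gain an arbitrarily small constant by time averaging, and this suffices.

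The argument for Theorems \ref{T1} and \ref{T2} has three steps.

In the first step (Section \ref{s3}) we construct approximate solutions by a formal expansion, in the spirit of \cite{RS}. A comparison estimate turns them into the exact solutions $U_\sigma$.

In the second step (Sections \ref{s4}--\ref{s6}) we treat an arbitrary minimal mass blow-up solution. Let $n(t)$ be the $L^2$ norm of its radiation. The local Virial quantity of Merle--Rapha\"el \cite{MR} shows that $n^2/\lambda^3$ is integrable in time. The almost conserved norm then gives $n=O(\lambda^N)$ for every $N$.

In the last step (Section \ref{s7}) the comparison estimate shows that such a solution is one of the $U_\sigma$.

Section \ref{s2} collects the preliminary material. The spectral statement made there is proved in the Appendix.

\section{Preliminaries}\label{s2}
We write $\ip fh=\operatorname{Re}\int f\bar h$, and operators are only assumed to be real-linear. The symbol $O(\lambda^\infty)$ means $O(\lambda^N)$ for every $N$. For a distribution $Z$ on $\R^2$, we write $Z=O_*(a)$ if $\|\langle y\rangle^{-k}Z\|_{H^{-2}}\lesssim a$ for a fixed large $k$. We often use the Gagliardo--Nirenberg inequalities
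\begin{equation}\label{GN}
\|f\|_3^3\lesssim\|f\|_2^2\|f\|_{H^1},\qquad \|f\|_4^2\lesssim\|f\|_2\|f\|_{H^1},\qquad \|f\|_6^3\lesssim\|f\|_2\|f\|_{H^1}^2 .
\end{equation}

\subsection{The Cauchy problem and Strichartz estimates}
Problem \eqref{nls} has a maximal solution in $C(I;H^1_0)$, which is unique in $L^\infty_{\rm loc}(I;H^1_0)$ and conserves mass and energy. If $T=\sup I<\infty$, then $\|\nabla u(t)\|_2\to\infty$ as $t\to T$. See \cite{Vlad,Caz,BGT04,Anton}.

In normal coordinates $z$ at a point $x$, let $g^{kl}=\delta^{kl}+O(|z|^2)$ be the inverse metric and $j=1+O(|z|^2)$ the volume density. On a small ball, $j^{1/2}\Delta j^{-1/2}$ equals $\partial_kg^{kl}\partial_l$ plus a bounded potential. Moreover $g^{kl}$ extends to a small, compactly supported perturbation of the Euclidean metric. The Strichartz and local smoothing estimates for such metrics give the following.

\begin{lemma}[\cite{ST,Tataru}]\label{L:str}
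Let $x$ range over a compact subset of the interior and let $r_0$ be small. Suppose $(i\partial_t+\Delta)f=F_1+F_2$ on an interval $I$ with $|I|\le1$, all three functions being supported in $B(x,4r_0)$. Then
\[
\|f\|_{L^4(I\times\Sigma)}\lesssim\|f\|_{L^\infty L^2}+\|F_1\|_{L^1L^2}+\|F_2\|_{L^2H^{-1/2}} .
\]
If $F_2=0$, the Littlewood--Paley pieces in normal coordinates at $x$ satisfy, for $\mu r\ge1$,
\[
\|P_\mu (j^{1/2}f)\|_{L^2(I\times\{|z|<r\})}\lesssim(r/\mu)^{1/2}\big(\|f\|_{L^\infty L^2}+\|F_1\|_{L^1L^2}\big).
\]
\end{lemma}

\subsection{Variational property of the ground state}
Put $\|f\|_{(\lambda)}^2=\|f\|_2^2+\lambda^2\|\nabla f\|_2^2$.

\begin{lemma}\label{L:var}
Let $u_k\in H^1_0(\Sigma)$ satisfy $\|u_k\|_2=\|Q\|_2$, $|E(u_k)|\le C$ and $\|\nabla u_k\|_2\to\infty$. Then there are $\lambda_k\to0$, $x_k\in\Sigma$ and $\gamma_k\in\R$ with
$\|u_k-\lambda_k^{-1}e^{i\gamma_k}Q(\operatorname{dist}(\cdot,x_k)/\lambda_k)\|_{(\lambda_k)}\to0$.
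\end{lemma}
\begin{proof}
Rescale by $\lambda_k=\|\nabla Q\|_2/\|\nabla u_k\|_2$. The rescaled surfaces converge locally to a plane or a half-plane, and in the second case we extend functions by zero. The bubble decomposition of \cite{HK}, whose proof is local, gives along a subsequence profiles $\phi^l\in H^1(\R^2)$ with
\[
\sum\|\phi^l\|_2^2\le\|Q\|_2^2,\qquad\sum\|\nabla\phi^l\|_2^2\le\|\nabla Q\|_2^2,\qquad\sum\|\phi^l\|_4^4=2\|\nabla Q\|_2^2 .
\]
By the sharp inequality $\|\phi\|_4^4\le2\|Q\|_2^{-2}\|\phi\|_2^2\|\nabla\phi\|_2^2$ of \cite{W83}, there is a single profile. It carries both norms and is an optimizer. Hence it equals $Q$ up to phase and translation, and the convergence is strong.
\end{proof}

\subsection{The linearized operator}
On $\R^2$ define
\[
\cV w=Q^2(2w+\bar w),\quad R(w)=Q(2|w|^2+w^2),\quad L=-\Delta+1-\cV,\quad A=-iL,\quad\Lambda=1+y\cdot\nabla .
\]
Let $\varrho$ be the real radial Schwartz function with $L\varrho=|y|^2Q$. We have
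\begin{equation}\label{alg}
L(iQ)=0,\quad L\nabla Q=0,\quad L\Lambda Q=-2Q,\quad L(iyQ)=-2i\nabla Q,\quad L(i|y|^2Q)=-4i\Lambda Q,
\end{equation}
as well as $\ip{\Lambda Q}Q=0$, $\ip{\Lambda Q}{|y|^2Q}=-\|yQ\|_2^2$ and $\ip\varrho Q=\frac12\|yQ\|_2^2$. The space
\[
H=\operatorname{span}\{iQ,\ \nabla Q,\ \Lambda Q,\ iyQ,\ i|y|^2Q,\ \varrho\}
\]
is invariant under $A$, and the form $\ip{\cdot}{i\,\cdot}$ is nondegenerate on it. Let $P$ be the projection onto $(iH)^\perp$ along $H$. It commutes with $A$. We recall the coercivity estimate \cite{W85,RS}
\begin{equation}\label{coer}
\ip{Lw}w\ge c\|w\|_{H^1}^2-C\big(\ip wQ^2+|\ip w{yQ}|^2+\ip w{|y|^2Q}^2+\ip w{i\varrho}^2\big).
\end{equation}
In particular $L$ is coercive on the range of $P$. Finally, put
\begin{equation}\label{q}
q(w)=\ip{R(w)}{\Lambda Q}=\ip{\cV w}w+\tfrac12\ip{(y\cdot\nabla\cV)w}w .
\end{equation}

\subsection{Spectral properties of the linearized operator}
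\begin{proposition}\label{P:spec}
The operator $A$ is invertible on the Schwartz functions in the range of $P$. Moreover there is $c_0>0$ with the following property. For every small $\eta>0$ there are $\ell\ge1$ and a symmetric operator $B_\eta=1+K$ such that:\\
(a) $\langle y\rangle^kK:L^2\to H^2$ is bounded for every $k$;\\
(b) $B_\eta H=0$, $\ip{B_\eta w}{Aw}=0$ for $w\in H^1$, and $c_0\|Pw\|_2^2\le\ip{B_\eta w}w\le c_0^{-1}\|Pw\|_2^2$;\\
(c) if $w=Pw\in L^2$ and $z(s)=e^{sA}w$, then
\[
\int_0^\ell\big(\|z\|_2^2-q(z)\big)\,ds\ge c_0\ell\|w\|_2^2,\qquad\Big|\int_0^\ell\ip{B_\eta z}{iR(z)}\,ds\Big|\le\eta\ell\|w\|_2^3 .
\]
\end{proposition}

\section{Existence of the special solutions $U_\sigma$}\label{s3}
\subsection{Moving coordinates}
We work in an interior open set with an orthonormal frame, which identifies each $T_x\Sigma$ with $\R^2$. Given $\ba=(\lambda,p,x,\xi,\gamma)$, with $\lambda>0$, $p,\gamma\in\R$ and $\xi\in\R^2$, we relate $u$ and $w$ by
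\begin{equation}\label{frame}
u(\exp_x(\lambda y))=\lambda^{-1}j(\lambda y)^{-1/2}e^{i\gamma+i\phi(y)}w(y),\qquad\phi(y)=\tfrac\lambda4\big(2\xi\cdot y+p|y|^2\big).
\end{equation}
Let $\chi$ be a radial cutoff with $0\le\chi\le1$, equal to $1$ for $|z|\le r_0$ and to $0$ for $|z|\ge2r_0$. We denote by $\cT_\ba w$ the function $u$ in \eqref{frame} multiplied by $\chi(\lambda y)$. Its adjoint $\cT^*_\ba u$ is $\chi(\lambda y)w$. Both are contractions in $L^2$. All estimates below are uniform when $(p,x,\xi)$ stays in a compact set and $\lambda$ is small.

Let $\ba$ depend on $t$ and set $ds=\lambda^{-2}dt$. A direct computation turns \eqref{nls} into
\begin{equation}\label{weq}
w_s=i(\Delta w-w+|w|^2w)+\cM(m)w+\mathcal R(w),\qquad\cM(m)=m_1\Lambda+m_2\cdot\nabla-i(m_3+m_4\cdot y+m_5|y|^2),
\end{equation}
where $m=(m_1,\dots,m_5)\in\R^7$ is given by
\begin{equation}\label{m}
\begin{gathered}
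m_1=\lambda(\dot\lambda-p),\qquad m_2=\lambda(\dot x-\xi),\qquad m_3=\lambda^2\big(\dot\gamma+\tfrac14|\xi|^2-\tfrac12\xi\cdot\dot x\big)-1,\\
m_4=\tfrac12(\lambda^3\dot\xi-\lambda p\,m_2),\qquad m_5=\tfrac14(\lambda^3\dot p-\lambda p\,m_1).
\end{gathered}
\end{equation}
With $D=\nabla+i\nabla\phi$, and all coefficients evaluated at $z=\lambda y$,
\begin{equation}\label{Rem}
\mathcal R(w)=iD_k\big((g^{kl}-\delta^{kl})D_lw\big)-i\lambda^2Ww+i(j^{-1}-1)|w|^2w+\lambda X\cdot Dw+\tfrac{\lambda^2}2(\operatorname{div}X)w .
\end{equation}
Here $W$ is a smooth real potential. The real vector field $X$ is linear in $\dot x$, and $-\dot x-X(z)$ is the velocity of a fixed point of $\Sigma$ in the moving coordinates. These coordinates are normal at every time, so $X(z)=cz^\perp+O(|z|^2)$ for some real $c$.

\subsection{A family of approximate solutions}
\begin{lemma}\label{L:app}
There are smooth functions $\Phi$ and $m^*$ of $(\lambda,p,x,\xi)$, with values in $\mathcal S(\R^2)$ and $\R^7$, such that
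\begin{equation}\label{orders}
\Phi=Q+O(\lambda^2),\qquad m_3^*=O(\lambda^2),\qquad m_1^*,m_2^*,m_4^*=O(\lambda^3),\qquad m_5^*=O(\lambda^4).
\end{equation}
The function $\Psi_\ba=\cT_\ba\Phi$ satisfies $\|\Psi_\ba\|_2=\|Q\|_2$. Along any $C^1$ path $\ba(t)$,
\begin{equation}\label{res}
\lambda^2\big[\partial_t\Psi_\ba-i(\Delta-V+|\Psi_\ba|^2)\Psi_\ba\big]=-\cT_\ba\cM(m-m^*)Q+O_{L^2}\big(\lambda|m-m^*|+\lambda^\infty\big).
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1.} We seek formal series $\Phi=Q+\sum_{k\ge2}\lambda^k\Phi_k$ and $m^*=\sum_{k\ge2}\lambda^km^{(k)}$, with coefficients smooth in $(p,x,\xi)$. They must solve \eqref{weq} with $m=m^*$ and satisfy $\|\Phi\|_2^2=\|Q\|_2^2$. When $m=O(\lambda^2)$, \eqref{m} gives $\lambda_s=O(\lambda^2)$ and $p_s,x_s,\xi_s=O(\lambda)$. Thus $\partial_s$ raises the order in $\lambda$ by at least one. The equation at order $k$ is
\begin{equation}\label{rec}
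A\Phi_k+\cM(m^{(k)})Q=-G_k,
\end{equation}
where $\lambda^kG_k$, with $G_k\in\mathcal S$, is the leading defect of the series truncated below order $k$.

The right side of \eqref{weq} is orthogonal to $w$. The mass of the truncated series is $\|Q\|_2^2+O(\lambda^k)$, so its $s$-derivative is $O(\lambda^{k+1})$. Hence $\ip{G_k}Q=0$. Set $\Phi_k=-A^{-1}PG_k+a_k\varrho$, and choose $a_k\in\R$ to satisfy the mass condition at order $k$. The map $m\mapsto\cM(m)Q$ is an isomorphism onto $\{h\in H:\ip hQ=0\}$. This space contains $(1-P)G_k$ and $A\varrho$, so \eqref{rec} determines $m^{(k)}$.

\textbf{Step 2.} Since $z^\perp\cdot\nabla$ annihilates radial functions, \eqref{Rem} gives $G_2=iF$, where $F$ is real and even. More precisely, $-F$ is the gradient at $Q$ of
\[
w\mapsto\int\tfrac12a^{kl}\partial_kw\,\partial_lw+\tfrac12W(0)w^2-\tfrac14aw^4,
\]
with $a^{kl}$ and $a$ homogeneous quadratic polynomials. This functional is invariant under $w\mapsto\mu w(\mu\,\cdot)$, so $\ip F{\Lambda Q}=0$. The operator $A$ exchanges real and imaginary functions and preserves parity. Hence $\Phi_2$ is real and even, and $m_1^{(2)},m_2^{(2)},m_4^{(2)}$ vanish.

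The term $G_3$ consists of the third order part of $\mathcal R(Q)$ and the real function $-2p\Phi_2$. Its imaginary part comes from the next Taylor coefficients of $g^{kl}$, $W$ and $j$, and from $y^\perp\cdot\xi\,Q$. It is therefore odd. So $\ip{G_k}{i\Lambda Q}=0$ for $k=2,3$. For these $k$ the mass condition reads $\ip{\Phi_k}Q=0$. Pairing \eqref{rec} with $i\Lambda Q$ now gives $m_5^{(2)}=m_5^{(3)}=0$.

\textbf{Step 3.} We sum both series by Borel's lemma and multiply $\Phi$ by a factor $1+O(\lambda^\infty)$ to make the mass exact. This gives \eqref{res} when $m=m^*$. The defect is affine in $m$. By \eqref{m}, \eqref{Rem} and $\Phi=Q+O(\lambda^2)$, its linear part is $-\cM(\cdot)Q+O(\lambda)$.
\end{proof}

By \eqref{m} and \eqref{orders}, the relation $m=m^*$ is a system of the form
\begin{equation}\label{ode}
\dot\lambda=p+O(\lambda^2),\quad\dot p=O(\lambda),\quad\dot x=\xi+O(\lambda^2),\quad\dot\xi=O(1),\quad\dot\gamma=\lambda^{-2}+O(1).
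\end{equation}
Its first four equations are autonomous and smooth up to $\lambda=0$. Given $\sigma$, we solve them with $(\lambda,p,x,\xi)(T)=(0,-\omega,x_0,v)$. Then $\lambda=\omega\tau+O(\tau^3)$, and we can choose $\gamma=\theta+\omega^{-2}\tau^{-1}+O(\tau)$. Call this path $\ba_\sigma$ and put $\Psi_\sigma=\Psi_{\ba_\sigma}$. Clearly
\begin{equation}\label{PsiS}
\|\Psi_\sigma-S_\sigma\|_2\lesssim\tau,\qquad\tau\|\nabla\Psi_\sigma\|_2\to\omega^{-1}\|\nabla Q\|_2 .
\end{equation}

\subsection{A comparison estimate}
\begin{lemma}\label{L:comp}
Consider two cases. In case (i), $U=\Psi_\sigma$. In case (ii), $U$ is an exact solution with $\|U\|_2=\|Q\|_2$ and $\|U-\Psi_\sigma\|_{H^1}=O(\tau^\infty)$. Let $u$ be a solution with $\|u\|_2=\|Q\|_2$ such that
\begin{equation}\label{boot}
\|u-U\|_2\le\tau^2,\qquad\|u-U\|_{H^1}\le C_1
\end{equation}
on an interval close enough to $T$. Then there are $C^1$ functions $\vartheta$ and $Y$ such that $h=e^{i\vartheta}u-U$ satisfies
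\[
|\vartheta|\lesssim\|u-U\|_2,\qquad|\dot\vartheta|\lesssim\tau^{-2}\|h\|_2+O(\tau^\infty),\qquad\|h\|_2^2\lesssim Y\lesssim\tau^{-2}\|h\|_2^2,
\]
and
\[
|\dot Y|\le C\tau^{-1}Y+O(\tau^\infty)\ \text{ in case (i)},\qquad|\dot Y|\le C\tau^{-1}Y+CY|\log Y|\ \text{ in case (ii)}.
\]
The constants depend only on $U$ and $C_1$.
\end{lemma}
\begin{proof}
Use the coordinates $\ba_\sigma$, so that $\lambda\approx\tau$, and let $z=\cT^*h$. Since $\ip Q\varrho\ne0$, the implicit function theorem gives a small $\vartheta$ with $\ip z{i\varrho}=0$. Then $\|h\|_2\lesssim\lambda^2$, $\|h\|_{H^1}\lesssim1$ and $\|z\|_{H^1}\lesssim\lambda$. Let $e$ stand for $O(\tau^\infty)$ in case (i) and for $0$ in case (ii). From \eqref{weq}, \eqref{Rem} and \eqref{GN},
\begin{equation}\label{zeq}
z_s=Az+i\vartheta_sQ+O_*\big(\lambda^2\|h\|_2+\lambda^2|\vartheta_s|+e\big).
\end{equation}
Here we used $L^1\subset H^{-2}$ for the term $R(z)$ and for the terms containing $U-\Psi_\sigma$. Pairing with $i\varrho$ gives $|\vartheta_s|\lesssim\|h\|_2+e$. Since $u$ and $U$ have the same mass, $|\ip zQ|\lesssim\lambda^2\|h\|_2$. Put
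\[
a=\big(\ip z{yQ},\ip z{|y|^2Q}\big),\qquad b=\big(\ip z{i\nabla Q},\ip z{i\Lambda Q}\big).
\]
By \eqref{alg} and \eqref{zeq},
\begin{equation}\label{ab}
|a_s|\lesssim|b|+\lambda^2\|h\|_2+e,\qquad|b_s|\lesssim\lambda^2\|h\|_2+e .
\end{equation}

Next fix one operator $B_\eta=1+K$. The $L^2$ identity for $h$ reads
\[
\tfrac12\partial_s\|h\|_2^2=\ip z{i\cV z+i\vartheta_sQ}+O\big(\lambda^2\|h\|_2^2+\|z\|_3^3+e\big)+\lambda^2J .
\]
The term $J$ is absent in case (i). In case (ii), with $\tilde U=U-\Psi_\sigma$,
\[
|J|\lesssim\int\big(\lambda^{-1}|\tilde U|+|\tilde U|^2\big)|h|^2+|h|^4 .
\]
We estimate $J$ as in the uniqueness proof of \cite{Vlad}. For $r\ge4$ we have $\|\tilde U\|_r\lesssim\sqrt r\,\|\tilde U\|_{H^1}$ and $\|h\|_{2r'}^2\lesssim\|h\|_2^{2-4/r}$. The choice $r=|\log\|h\|_2|$ gives $|J|\lesssim\|h\|_2^2\,|\log\|h\|_2|$. Also $\|z\|_3^3\lesssim\lambda\|h\|_2^2$.

Now pair \eqref{zeq} with $Kz$ and add. The main terms are $\ip{B_\eta z}{Az+i\vartheta_sQ}=0$. Therefore
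\begin{equation}\label{Nh}
\big|\partial_s\big(\|h\|_2^2+\ip{Kz}z\big)\big|\lesssim\lambda\|h\|_2^2+\lambda^2|J|+e .
\end{equation}
Define
\[
Y=\|h\|_2^2+\ip{Kz}z+C_2|a|^2+\tau^{-2}|b|^2 .
\]
We have $\|z\|_2\le\|h\|_2$ and $\|(1-P)z\|_2\lesssim|a|+|b|+\lambda^2\|h\|_2$. By Proposition \ref{P:spec}(b), $Y\gtrsim\|h\|_2^2$ when $C_2$ is large. The bounds on $\dot Y=\lambda^{-2}Y_s$ follow from \eqref{ab} and \eqref{Nh}.
\end{proof}

\subsection{Construction of $U_\sigma$}
\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
Let $t_k\uparrow T$ and let $u_k$ be the solution with $u_k(t_k)=\Psi_\sigma(t_k)$. Suppose \eqref{boot} holds on $[t,t_k]$ with $U=\Psi_\sigma$ and $C_1=1$. Then $Y(t_k)=\vartheta(t_k)=0$, and Lemma \ref{L:comp} gives $\frac d{dt}(\tau^{-C}Y)\ge-O(\tau^\infty)$. So $Y$, $\vartheta$ and $\|u_k-\Psi_\sigma\|_2$ are $O(\tau^\infty)$, uniformly in $k$.

By \eqref{res}, $\frac d{dt}E(\Psi_\sigma)=O(\tau^\infty)$. Hence $E(u_k)-E(\Psi_\sigma(t))=O(\tau^\infty)$. Expanding the energy around $\Psi_\sigma$ gives
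\[
\|\nabla(u_k-\Psi_\sigma)\|_2^2\lesssim\tau^{-2}\|u_k-\Psi_\sigma\|_2+O(\tau^\infty)=O(\tau^\infty).
\]
This improves \eqref{boot}. By continuity, the estimates hold on $[T_0,t_k]$ for some $T_0$ independent of $k$.

Since $H^1_0(\Sigma)\subset L^4(\Sigma)$ is compact, a subsequence converges locally uniformly in time, in $L^2\cap L^4$, to a solution $U_\sigma$ with
\begin{equation}\label{Usig}
\|U_\sigma\|_2=\|Q\|_2,\qquad\|U_\sigma-\Psi_\sigma\|_{H^1}=O(\tau^\infty).
\end{equation}
Together with \eqref{PsiS}, this proves the theorem.
\end{proof}

\section{Modulation analysis}\label{s4}
From now on $u$ is as in Theorem \ref{T2}, and $t$ is close to $T$.

\begin{lemma}\label{L:mod}
There is a $C^1$ path $\ba(t)$ such that $\lambda(t)\to0$, $x(t)$ tends to an interior point $x_0$, and $p,\xi$ are bounded. The remainders
\[
\tilde u=u-\Psi_\ba,\qquad\eps=\cT_\ba^*\tilde u,\qquad n=\|\tilde u\|_2
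\]
satisfy
\begin{gather}
\eps\perp yQ,\ |y|^2Q,\ i\nabla Q,\ i\Lambda Q,\ i\varrho,\label{orth}\\
n+\|\eps\|_{H^1}\lesssim\lambda\lesssim T-t,\qquad\|\tilde u\|_{H^1}\lesssim1,\qquad2\ip\eps Q=-n^2+O(\lambda^2n).\label{apri}
\end{gather}
Moreover
\begin{gather}
\eps_s=A\eps+iR(\eps)+\cM(m-m^*)Q+O_*(\lambda^2n+\lambda^\infty),\label{eeq}\\
|m-m^*|\lesssim n^2+\lambda^2n+O(\lambda^\infty),\label{mest}\\
p_s=\frac4{\|yQ\|_2^2}\,\frac{n^2-q(\eps)}\lambda+O(\lambda n+\lambda^3).\label{peq}
\end{gather}
\end{lemma}
\begin{proof}
We first consider times at which the center given by Lemma \ref{L:var} lies in a fixed compact subset of the interior. Finitely many frames cover this set.

\textbf{Step 1.} By Lemma \ref{L:var} and the implicit function theorem, $u=\cT_\ba Q+f$ with $p=\xi=0$, $\|f\|_{(\lambda)}=o(1)$ and $\cT_\ba^*f\perp yQ,|y|^2Q,i\varrho$. The mass condition gives $\ip{\cT_\ba^*f}Q=O(\|f\|_2^2+\lambda^\infty)$.

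Expand $\lambda^2E(u)+\frac12\|u\|_2^2=\frac12\|Q\|_2^2+O(\lambda^2)$ around $\cT_\ba Q$. The Euclidean energy of $Q$ vanishes, and the geometry enters at order $\lambda^2$. So the constant term is $\frac12\|Q\|_2^2+O(\lambda^2)$ and the linear term is $O(\lambda^2\|f\|_2)$. For the quadratic term, we split $f$ by a quadratic partition of unity at a large fixed radius in $y$. We apply \eqref{coer} to the inner part, while on the outer part $\cV$ is small. This bounds the quadratic term from below by $c\|f\|_{(\lambda)}^2-O(\lambda^\infty)$. The higher terms are $o(\|f\|_{(\lambda)}^2)$ by \eqref{GN}. Thus $\|f\|_{(\lambda)}\lesssim\lambda$.

\textbf{Step 2.} The pairings of $\cM(m)Q$ with the seven functions in \eqref{orth} form an invertible linear function of $m$. We apply the implicit function theorem again, in the variables $(\log\lambda,\lambda p,x/\lambda,\lambda\xi,\gamma)$, starting from Step 1. This gives \eqref{orth} after a change of size $O(\lambda)$ in these variables. So $p,\xi=O(1)$ and $\|\tilde u\|_{(\lambda)}\lesssim\lambda$. Since $\nabla\phi$ is bounded on the support of $\eps$, also $\|\eps\|_{H^1}\lesssim\lambda$. The last relation in \eqref{apri} follows from $\|u\|_2=\|\Psi_\ba\|_2$.

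\textbf{Step 3.} Subtract \eqref{res} from \eqref{nls} and use \eqref{weq}. The cubic term in $\tilde u$ is $O(\lambda^2n)$ in $L^2$ by \eqref{GN}. The terms coming from $\Phi-Q$, $\mathcal R$, $\cM(m^*)\eps$ and the cutoff are $O_*(\lambda^2n+\lambda|m-m^*|)$. So \eqref{eeq} holds with an additional error $O_*(\lambda|m-m^*|)$.

Pair this equation with the functions in \eqref{orth}. By \eqref{alg}, $A\eps$ contributes only multiples of $\ip\eps Q$. This gives \eqref{mest}, and hence \eqref{eeq}. The pairing with $i\Lambda Q$ reads
\[
2\ip\eps Q+q(\eps)+\|yQ\|_2^2(m_5-m_5^*)=O(\lambda^2n+\lambda^\infty).
\]
Since $p_s=4m_5/\lambda+pm_1$, we obtain \eqref{peq} from \eqref{orders} and \eqref{apri}.

Finally, \eqref{mest} gives $|\dot x|+|\dot\lambda|\lesssim1$. In case (b) of Theorem \ref{T2}, the center lies near $\Sigma_0$ along a sequence of times tending to $T$. Its speed is bounded, so it stays in a compact neighborhood of $\Sigma_0$ from some time on. In both cases $x(t)$ converges and $\lambda\lesssim T-t$. We then use the frame at $x_0$ chosen in Section \ref{s3}.
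\end{proof}

\section{Virial analysis and the almost conserved norm}\label{s5}
Fix a small $\eta>0$, and take $B_\eta=1+K$ and $\ell$ from Proposition \ref{P:spec}. The constants $c_1$ and $C_0$ below are independent of $\eta$. All other constants, and how close $t$ must be to $T$, may depend on it. Define
\[
\cN=n^2+\ip{K\eps}\eps=(n^2-\|\eps\|_2^2)+\ip{B_\eta\eps}\eps,\qquad\nu=\cN^{1/2}.
\]
By \eqref{orth} and \eqref{apri}, $\|(1-P)\eps\|_2=o(n)$. Hence $\nu\approx n$, with constants independent of $\eta$.

\begin{lemma}\label{L:N}
We have
\begin{equation}\label{Neq}
\tfrac12\cN_s=\ip{B_\eta\eps}{iR(\eps)}+O(\lambda^2n^2+\lambda^\infty n).
\end{equation}
In particular $|\nu_s|\lesssim\lambda\nu+O(\lambda^\infty)$.
\end{lemma}
\begin{proof}
In the $L^2$ identity for $\tilde u$, the terms $i(\Delta-V)\tilde u$ and $i|\tilde u|^2\tilde u$ contribute nothing. The remaining terms are localized at the bubble. By \eqref{res} and \eqref{mest},
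\[
\tfrac12(n^2)_s=\ip\eps{i\cV\eps+iR(\eps)+\cM(m-m^*)Q}+O(\lambda^2n^2+\lambda^\infty n).
\]
Add the pairing of \eqref{eeq} with $K\eps$, which is allowed by Proposition \ref{P:spec}(a). By part (b), $\ip{B_\eta\eps}{A\eps}=0$ and $\ip{B_\eta\eps}{\cM(m-m^*)Q}=0$. This proves \eqref{Neq}. The cubic term is $O(n\|\eps\|_4^2)=O(\lambda n^2)$.
\end{proof}

Since $\lambda\lesssim T-t$, we have $s\to\infty$ as $t\to T$. Let $I_k=[k\ell,(k+1)\ell]$. A subscript $k$ denotes the value at $s=k\ell$.

\begin{proposition}[Virial estimate]\label{P:vir}
For every $N\ge4$ and all large $k$,
\begin{align}
p_{k+1}-p_k&\ge c_1\ell\,\nu_k^2/\lambda_k-C\lambda_k^3,\label{V1}\\
|\nu_{k+1}-\nu_k|&\le C_0\eta\ell\,\nu_k^2+C\lambda_k^2\nu_k+C\lambda_k^N,\label{V2}\\
\lambda_{k+1}&=\lambda_k\big(1+\ell\lambda_kp_k+O(\lambda_k^2)\big).\label{V3}
\end{align}
\end{proposition}
\begin{proof}
By Lemma \ref{L:mod}, $\lambda_s/\lambda=\lambda p+O(\lambda^2)$ and $p_s=O(\lambda)$. This gives \eqref{V3}. If $n_k\le\lambda_k^N$, then \eqref{V1} and \eqref{V2} follow from \eqref{peq} and Lemma \ref{L:N}. So assume $n_k\ge\lambda_k^N$. Then Lemma \ref{L:N} gives $\nu=(1+o(1))\nu_k$ on $I_k$.

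\textbf{Step 1: space-time bounds.} Let $\chi_1$ be a cutoff equal to $1$ on $B(x_k,3r_0)$ and supported in $B(x_k,4r_0)$. Then $(i\partial_t+\Delta)(\chi_1\tilde u)=F_1+F_2$ with $F_2=[\Delta,\chi_1]\tilde u$. By \eqref{res}, \eqref{GN} and Lemma \ref{L:mod}, $\|F_1\|_2\lesssim\lambda^{-2}n_k$. In the variable $t$, the interval $I_k$ has length $O(\lambda_k^2)$. Since $\|\tilde u\|_{H^1}\lesssim1$, on this interval
\begin{equation}\label{F}
\|F_1\|_{L^1L^2}\lesssim n_k,\qquad\|F_2\|_{L^2H^{-1/2}}\lesssim\lambda_kn_k^{1/2},\qquad\|F_2\|_{L^1L^2}\lesssim\lambda_k^2 .
\end{equation}
The space-time $L^4$ norm is scale invariant, so Lemma \ref{L:str} gives
\begin{equation}\label{L4}
\|\eps\|_{L^4(I_k\times\R^2)}^2\lesssim n_k^2+\lambda_k^2n_k .
\end{equation}

\textbf{Step 2: small radiation.} Let $M\geq1$ be fixed and suppose $n_k\le M\lambda_k^2$. Then \eqref{peq} gives $|p_s|\lesssim_M\lambda_k^3$, which proves \eqref{V1}. By \eqref{L4}, the cubic term in \eqref{Neq} has integral $O_M(\lambda_k^2n_k^2)$ over $I_k$. This proves \eqref{V2}.

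\textbf{Step 3: large radiation.} We claim that for $M$ and $k$ large, $n_k\ge M\lambda_k^2$ implies
\begin{equation}\label{claim}
\int_{I_k}\big(n^2-q(\eps)\big)ds\ge\tfrac12\min(c_0,1)\,\ell n_k^2,\qquad\Big|\int_{I_k}\ip{B_\eta\eps}{iR(\eps)}ds\Big|\le2\eta\ell n_k^3 .
\end{equation}
With \eqref{peq} and \eqref{Neq}, this gives \eqref{V1} and \eqref{V2}. Indeed, the error in \eqref{peq} is then $O(M^{-1}n_k^2/\lambda_k)$.

Suppose \eqref{claim} fails along a sequence with $k\to\infty$ and $n_k/\lambda_k^2\to\infty$. Put $z_k(s)=\eps(k\ell+s)/n_k$ for $0\le s\le\ell$. This sequence is bounded in $L^\infty L^2$, and in $L^4L^4$ by \eqref{L4}. By \eqref{eeq}, $\partial_sz_k=Az_k+O_*(o(1))$. So a subsequence converges weakly in $L^2$, for every $s$, to $z(s)=e^{sA}w$. Here $\|w\|_2\le1$, and $w=Pw$ by \eqref{orth} and \eqref{apri}.

The convergence is strong in $L^3_{\rm loc}([0,\ell]\times\R^2)$. To see this, rescale $\chi_1\tilde u/n_k$ with the frozen parameters $(\lambda_k,x_k)$. By the last bound in \eqref{F}, we may apply the smoothing estimate of Lemma \ref{L:str}, with $r$ a multiple of $\lambda_k$. It bounds the rescaled functions in $L^2H^{1/4}_{\rm loc}$. Their time derivatives are bounded in $L^\infty H^{-2}_{\rm loc}$. So they are precompact in $L^2_{\rm loc}$, and in $L^3_{\rm loc}$ by the $L^4$ bound. They differ from $z_k$ by a factor and a change of variables which, along a subsequence, converge locally uniformly to $e^{i\theta_0-is}$ and in $C^1_{\rm loc}$ to the identity. The same compactness therefore holds for $z_k$.

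Since $Q$ decays and $K$ is compact, we can pass to the limit in $\int q(z_k)$ and in $\int\ip{B_\eta z_k}{iR(z_k)}$. The quantity $\cN/n_k^2$ is asymptotically constant on $I_k$, and $\ip{B_\eta z}z$ is constant. Hence
\[
\frac{n(k\ell+s)^2}{n_k^2}\longrightarrow1+\ip{Kw}w-\ip{Kz(s)}{z(s)}=1-\|w\|_2^2+\|z(s)\|_2^2 .
\]
Proposition \ref{P:spec}(c) now shows that \eqref{claim} holds far along the subsequence, a contradiction.
\end{proof}

\section{Convergence to an approximate solution}\label{s6}
\begin{proposition}\label{P:conv}
There is a parameter $\sigma$ such that $\|u-\Psi_\sigma\|_2=O(\tau^\infty)$ and $\|u-\Psi_\sigma\|_{H^1}\lesssim1$.
\end{proposition}
\begin{proof}
Choose $\eta$ so small that $8C_0^2\eta^2\le c_1$. Note that $\sum_{l\ge k}\lambda_l^2\lesssim\tau_k\to0$.

\textbf{Step 1: integrability.} Since $p$ is bounded, \eqref{V1} shows that
\[
D_k=\ell\sum_{l\ge k}\nu_l^2/\lambda_l
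\]
is finite and that $p_k$ has a limit $p_T$. By \eqref{V3} and $\lambda_k\to0$, we have $p_T\le0$. Put $\bar\lambda_k=\sup_{l\ge k}\lambda_l$. Summing \eqref{V1} gives $c_1D_k\le-p_k+C\tau_k\bar\lambda_k$. In particular $p_l\lesssim\bar\lambda_k$ for $l\ge k$, and \eqref{V3} gives $\bar\lambda_k\le\lambda_k+C\tau_k\bar\lambda_k$. So for large $k$,
\begin{equation}\label{Dk}
\bar\lambda_k\le2\lambda_k,\qquad0\le c_1D_k\le-p_k+\lambda_k .
\end{equation}

\textbf{Step 2: rapid decay.} In \eqref{V2} we use $C\lambda^2\nu\le C_0\eta\ell\nu^2+C'\lambda^4$, and we sum from $k$ to infinity. Since $\nu_l\to0$, this gives $\nu_k\le4C_0\eta\lambda_kD_k+C\lambda_k^2$. By \eqref{Dk} and the choice of $\eta$,
\[
C_0\eta\,\nu_k\le-\tfrac12\lambda_kp_k+C\lambda_k^2 .
\]
Inserting this into \eqref{V2}, we obtain
\[
\nu_{k+1}\ge\nu_k\big(1+\tfrac12\ell\lambda_kp_k-C\lambda_k^2\big)-C\lambda_k^N .
\]
By \eqref{V3}, the sequence $a_k=\nu_k\lambda_k^{-1/2}$ therefore satisfies
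\[
a_{k+1}\ge(1-C\lambda_k^2)a_k-C\lambda_k^{N-1/2}.
\]
But $a_k\to0$, because $\nu\lesssim\lambda$. Hence $a_k\lesssim\sum_{l\ge k}\lambda_l^{N-1/2}\lesssim\lambda_k^{N-5/2}$. Since $N$ is arbitrary, Lemma \ref{L:N} gives $n=O(\lambda^\infty)$.

\textbf{Step 3: the parameters.} By \eqref{mest}, the path $\ba(t)$ solves \eqref{ode} up to errors $O(\lambda^\infty)$. Suppose $p_T=0$, and put $\bar\lambda(t)=\sup_{[t,T)}\lambda$. Then $|p|\lesssim\tau\bar\lambda$, so $\bar\lambda\lesssim\tau^2\bar\lambda+\tau\bar\lambda^2$. This is impossible for small $\tau$. Thus $p_T=-\omega<0$ and $\lambda\approx\tau$.

Let $v=\lim_{t\to T}\xi(t)$. By Gronwall's lemma, $(\lambda,p,x,\xi)$ differs by $O(\tau^\infty)$ from the solution of \eqref{ode} with final value $(0,-\omega,x_0,v)$. The derivatives of the two phases then also differ by $O(\tau^\infty)$. For a suitable $\theta$ we get $\ba-\ba_\sigma=O(\tau^\infty)$. The proposition follows from Step 2 and \eqref{apri}.
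\end{proof}

\section{Uniqueness and the classification result}\label{s7}
\begin{lemma}\label{L:uniq}
Let $u$ be a solution with $\|u\|_2=\|Q\|_2$, $\|u-\Psi_\sigma\|_2=O(\tau^\infty)$ and $\|u-\Psi_\sigma\|_{H^1}\lesssim1$. Then $u=U_\sigma$.
\end{lemma}
\begin{proof}
By \eqref{Usig}, case (ii) of Lemma \ref{L:comp} applies with $U=U_\sigma$, and $Y,\vartheta=O(\tau^\infty)$. Suppose $Y(t_0)>0$ for some $t_0$ near $T$. While $Y$ stays positive, $y=-\log Y$ satisfies $\dot y\le C\tau^{-1}+Cy$. Gronwall's lemma gives $y\lesssim|\log\tau|$ on $[t_0,T)$. Then $Y$ is bounded from below by a power of $\tau$, a contradiction.

So $e^{i\vartheta}u=U_\sigma$ near $T$. Both $u$ and $U_\sigma$ are nonzero solutions, so $\vartheta$ is constant. It tends to $0$, and hence $u=U_\sigma$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Proposition \ref{P:conv} and Lemma \ref{L:uniq} give $u=U_\sigma$ for some $\sigma$. If also $u=U_{\sigma'}$, then the blow-up times agree and $\|S_\sigma-S_{\sigma'}\|_2\to0$. Comparing the moduli gives equal $x_0$, $v$ and $\omega$. Comparing the phases then gives equal $\theta$.
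\end{proof}

\appendix
\section{Spectral properties of the linearized operator}
\begin{proof}[\textbf{Proof of Proposition \ref{P:spec}}]
\textbf{Step 1: a positive operator.} Set
\[
\tilde L=LP+(1-P)^*(1-P),\qquad\tilde A=-i\tilde L,\qquad A_0=i(\Delta-1).
\]
By \eqref{coer}, $\ip{\tilde L\cdot}\cdot$ is an equivalent scalar product on $H^1$. For this product $\tilde A$ is skew-adjoint and invertible. It commutes with $P$ and equals $A$ on the range of $P$. The difference $\mathcal W=\tilde A-A_0$ is $i\cV$ plus a finite rank operator with Schwartz kernel.

For real $\kappa$ let $J(\kappa)=(\kappa-\tilde A)^{-1}$ and $J_0(\kappa)=(\kappa-A_0)^{-1}$. Since $\tilde A$ has no real eigenvalue, the Fredholm alternative and a Neumann series give $\|J(\kappa)\|_{L^2\to L^2}\lesssim\langle\kappa\rangle^{-1}$. The identity $J=J_0+J_0\mathcal WJ$ and elliptic regularity show that $\tilde A^{-1}$ preserves $\mathcal S$. This proves the first assertion.

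\textbf{Step 2: the conserved norm.} Let $|\tilde A|=(-\tilde A^2)^{1/2}$ and $B=\tilde L|\tilde A|^{-1}=i\tilde A|\tilde A|^{-1}$. The same formula with $A_0$ in place of $\tilde A$ gives the identity operator. The spectral theorem therefore yields
\[
B-1=\frac i\pi\int_\R(J-J_0)\,d\kappa=\frac i\pi\int_\R\big(J_0\mathcal WJ_0+J_0\mathcal WJ_0\mathcal WJ\big)\,d\kappa .
\]
We claim that $\langle y\rangle^k(B-1):L^2\to H^2$ is bounded for every $k$. On polynomially weighted spaces, $J_0:L^2\to H^a$ has norm $O(\langle\kappa\rangle^{a/2-1})$ for $0\le a\le2$. So the second integrand has norm $O(\langle\kappa\rangle^{-2})$ from $L^2$ to weighted $H^2$. The same is true of the finite rank part of the first.

It remains to treat $J_0\cV J_0$. Write $\cV=\cV_1+\cV_2$, with $\cV_1w=2Q^2w$ and $\cV_2w=Q^2\bar w$. Since $[\Delta,Q^2]$ has order one,
\[
\cV_1J_0=(\kappa-A_0)^{-1}\cV_1+O(\langle\kappa\rangle^{-3/2}),\qquad\cV_2J_0=(\kappa+A_0)^{-1}\cV_2+O(\langle\kappa\rangle^{-3/2})
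\]
as operators from $L^2$ to weighted $L^2$. The claim follows from
\[
\int_\R J_0^2\,d\kappa=0,\qquad\int_\R J_0(\kappa+A_0)^{-1}d\kappa=\pi(1-\Delta)^{-1}.
\]

Thus $B$ is bounded, symmetric and nonnegative on $L^2$. It is invertible because $(-iB)^2=-1$. So $\ip{B\cdot}\cdot$ is an equivalent scalar product on $L^2$. For this product $\tilde A$ is skew-adjoint and $P$ is orthogonal. We use it from now on, and we work in the range of $P$.

\textbf{Step 3: the point spectrum.} Let $\zeta(s)=e^{sA}\zeta(0)$ lie in a finite-dimensional invariant space, which is contained in $H^2$. Put $\Lambda_r=X_r\cdot\nabla+\frac12\operatorname{div}X_r$, where $X_r=y\chi(y/r)$. As $r\to\infty$,
\[
-\tfrac12\partial_s\ip{i\Lambda_r\zeta}\zeta=\ip{\Lambda_r\zeta}{L\zeta}=\|\nabla\zeta\|_2^2+\tfrac12\ip{(y\cdot\nabla\cV)\zeta}\zeta+o(1)\|\zeta\|_{H^1}^2 .
\]
The left side has zero mean over long times. By \eqref{q} and the conservation of $\ip{L\zeta}\zeta$,
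\begin{equation}\label{virthm}
\lim_{\ell\to\infty}\frac1\ell\int_0^\ell\big(\|\zeta\|_2^2-q(\zeta)\big)ds=\ip{L\zeta}\zeta ,
\end{equation}
uniformly on bounded subsets of that space. The left side is at most $C\ip{B\zeta}\zeta$, and $L=B|\tilde A|$. Hence all eigenvalues of $|\tilde A|$ on the range of $P$ lie in a fixed interval $[c,C]$.

Eigenfunctions of $|\tilde A|$ with eigenvalue $\mu\ne1$ are Schwartz functions. Indeed, after complexification they are sums of functions $f\in L^2$ solving $(-\Delta+1\pm\mu)f=h$, with $h$ rapidly decaying. If the symbol vanishes on a circle, then $f\in L^2$ forces the smooth function $\hat h$ to vanish there as well. In every case $\hat f$ is smooth, with all derivatives in $L^2$. Ellipticity gives the smoothness of $f$.

\textbf{Step 4: choice of $B_\eta$.} By Duhamel's formula and the Euclidean Strichartz and smoothing estimates,
\[
\int_0^\ell\|e^{sA}w\|_4^4\,ds\lesssim\ell\|w\|_2^4\qquad(\ell\ge1),
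\]
and the map $w\mapsto\langle y\rangle^{-1}e^{sA}w$ is compact from $L^2$ to $L^2([0,1]\times\R^2)$. This compactness has two consequences. The map has small norm on the part of the point spectral subspace orthogonal to a large finite-dimensional invariant space. On the continuous spectral subspace, the uniform RAGE theorem \cite[\S5.4]{CFKS} applies.

So, given $\delta>0$, there is an orthogonal projection $P_b$ onto a finite-dimensional invariant space with the following property. For all large $\ell$ and all $w=Pw$, the decomposition $z=e^{sA}w=\zeta+r$, with $\zeta=P_bz$, satisfies
\begin{equation}\label{rage}
\frac1\ell\int_0^\ell\|\langle y\rangle^{-1}r\|_2^2\,ds\le\delta^2\|w\|_2^2 .
\end{equation}
Define
\[
B_\eta=P^*B\big(1-(1-|\tilde A|)P_b\big)P,\qquad\text{so that}\qquad B_\eta z=L\zeta+Br .
\]
The factor $1-|\tilde A|$ annihilates the eigenfunctions with $\mu=1$. Thus (a) and (b) follow from Steps 2 and 3, with $c_0$ independent of $\delta$.

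\textbf{Step 5: proof of (c).} Normalize $\|w\|_2=1$. Since $\ip{B\zeta}r=0$ and $B-1$ is localized,
\[
\|z\|_2^2-q(z)=\|\zeta\|_2^2-q(\zeta)+\|r\|_2^2+O\big(\|\langle y\rangle^{-1}r\|_2\big).
\]
For small $\delta$ and large $\ell$, the first inequality in (c) follows from \eqref{virthm}, \eqref{coer} and \eqref{rage}.

For the second, Step 3 gives $\|\zeta\|_\infty+\|L\zeta\|_\infty\lesssim1$, uniformly in $P_b$. Therefore
\[
\ip{B_\eta z}{iR(z)}=\ip{L\zeta}{iR(\zeta)}+O\big(\|\langle y\rangle^{-1}r\|_2(1+\|z\|_4^2)\big).
\]
The first term equals $\ip{\zeta_s}{R(\zeta)}=\frac13\partial_s\ip{R(\zeta)}\zeta$. By \eqref{rage}, the mean of $\ip{B_\eta z}{iR(z)}$ over $[0,\ell]$ is thus $O(\ell^{-1}+\delta)$. We take $\delta$ small and then $\ell$ large.
\end{proof}

\end{document}
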